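\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}

\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\pu}[1]{\{\!\{#1\}\!\}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\cg}{cov.gon}

\begin{document}
\title[Degree of irrationality of hypersurfaces]
{Degree of irrationality of hypersurfaces\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a very general complex hypersurface of degree $d$ has degree of
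irrationality at least $(d-3)/2$, whatever its dimension.
A multiplicative bound holds for complete intersections of large dimension.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec.introduction}

Let $X\subset\PP^{n+1}$ be a smooth complex hypersurface of degree $d\ge 2$ and
dimension $n\ge 1$.
Its distance from being rational is measured by the
\emph{degree of irrationality} $\irr(X)$, the least degree of a dominant
rational map $X\dashrightarrow\PP^n$.
Projection from a point of $X$ gives
\begin{equation}
\label{eqn.upper}
\irr(X)\le d-1.
\end{equation}
A basic problem is to decide how far this can be improved when $X$ is
\emph{very general}, which for us means that the coefficients of the defining
equations are algebraically independent over $\Q$.

When the degree is large compared with the dimension, one can use the positivity
of the canonical bundle.
Building on \cite{BCD}, Bastianelli, De Poi, Ein, Lazarsfeld, and Ullery
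\cite{BDELU} showed that \eqref{eqn.upper} is an equality for very general $X$
with $d\ge 2n+1$.
The first Fano hypersurfaces with large degree of irrationality were found by
Chen and Stapleton \cite{CS}, using Koll\'ar's reduction to positive
characteristic \cite{kollar95}.
Their estimate was recently sharpened by Fiammengo \cite{fiammengo}, whose
result gives
$$\irr(X)\ge \min\big\{p,\ (p+1)\lfloor d/p\rfloor-n\big\}$$
for very general $X$ of dimension $n\ge 3$ and every prime $p\le d$.

These bounds are vacuous once $n\ge 3d/2$.
In that range the work has concerned rationality itself.
Schreieder \cite{slopes} proved that a very general $X$ of dimension $n\ge3$ is
stably irrational for $d\ge\log_2n+2$.
The dependence on $n$ was removed by Hotchkiss \cite{hotchkiss} for $d\ge 5$,
and by B\"ohning, Graf von Bothmer, Pirutka, and Zhang \cite{BBPZ} for $d=4$.
For fixed $d$ and large $n$, these results give $\irr(X)\ge 2$.

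We show that $\irr(X)$ grows linearly with $d$, uniformly in $n$.
The argument applies to a smaller invariant.
For a variety $X$ of dimension $n$ over an algebraically closed field, let
$\sigma(X)$ be the minimum of $\deg(p)\deg(q)$, over all $l\ge 0$ and all
varieties $Z$ of dimension $n+l$ with dominant rational maps
\begin{equation}
\label{eqn.corr}
p\colon Z\dashrightarrow X\times\PP^l,\qquad
q\colon Z\dashrightarrow\PP^{n+l}.
\end{equation}
This is a stable version of the correspondence degree between $X$ and $\PP^n$,
in the sense of Lazarsfeld and Martin \cite{LM}.
It is a birational invariant, and $\sigma(X)\le\irr(X\times\PP^l)$ for all $l$.

\begin{theo}
\label{thm.main}
Let $X\subset\PP^{n+1}$ be a very general complex hypersurface of degree
$d\ge 2$ and dimension $n\ge 1$, with $(n,d)\ne(6,9)$.
Then $\sigma(X)\ge\lfloor (d-1)/2\rfloor$.
In particular, for every $l\ge 0$,
$$\Big\lfloor\frac{d-1}{2}\Big\rfloor\le\irr(X\times\PP^l)\le d-1.$$
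For $(n,d)=(6,9)$ we have $\sigma(X)\ge 3$.
\end{theo}

For instance, when $n$ is sufficiently large in terms of $d$, the hypersurface
$X$ is unirational \cite{HMP}, so there are unirational hypersurfaces with
arbitrarily large degree of irrationality.
We do not determine whether equality holds in \eqref{eqn.upper} in every
dimension.

For complete intersections one expects bounds which are multiplicative in the
degrees \cite{BDELU}.
Chen, Church, and Zhao \cite{CCZ} proved such bounds for degrees that are large
compared with the dimension.
We treat the opposite range.

\begin{theo}
\label{thm.ci}
Let $X\subset\PP^N$ be a very general complex complete intersection of
$c\ge 2$ hypersurfaces, of degrees $d_1,\ldots,d_c\ge 4$, and put
$$E=\prod_{j=1}^c\big(\lfloor d_j/2\rfloor-1\big).$$
If $N\ge\max\{16c^2,E\}$, then $\irr(X)\ge\sigma(X)\ge E$.
\end{theo}

To prove Theorem \ref{thm.main}, we let $X$ acquire multiplicity
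$e=\lfloor(d-1)/2\rfloor$ along an intersection of quadrics $S$, and we follow a
point of $X$ which specializes to the generic point of $S$.
As part of a rationally parametrized family of zero-cycles of degree less than
$e$, this point cannot move along $S$, because $S$ is not covered by curves of
small gonality.
It cannot leave $S$ either, because the projectivized normal cone has no points
of small degree over the function field of $S$.

Several ingredients come from earlier work.
Quartics singular along a subvariety cut out by quadrics, with an anisotropic
form in the normal directions, are the basis of \cite{BBPZ}; there the
subvariety is a Segre variety, and the obstruction is an unramified cohomology
class.
Diagonal forms of higher degree with monomial coefficients were used by
Schreieder \cite{torsion} to bound torsion orders.
Specialization of $R$-equivalence is due to Koll\'ar \cite{kollar04} and Madore
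\cite{madore}, and was applied to rationality questions by Colliot-Th\'el\`ene
and Pirutka \cite{CTP}.
We apply it to a Hilbert scheme of points.

\section{Covering gonality}
\label{sec.gonality}

Let $k$ be an algebraically closed field of characteristic $0$, and let $S$ be a
projective variety over $k$ of positive dimension.
(Varieties are integral.)
A \emph{covering family} is a smooth projective family of connected curves
$\cC\to B$ over a variety $B$, with a dominant morphism $\cC\to S$ which maps
the general fiber birationally onto its image.
The \emph{covering gonality} $\cg(S)$ is the least gonality of the general
fiber of a covering family.
By \cite[Thm.\ A]{BDELU}, a smooth complex hypersurface $X\subset\PP^{n+1}$ of
degree $d\ge n+2$ satisfies
\begin{equation}
\label{eqn.bdelu}
\cg(X)\ge d-n.
\end{equation}

\begin{lemm}
\label{lem.generic}
Let $S$ be as above.
\begin{itemize}
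\item[(i)] Let $F$ be an extension of $k$, and let $\Gamma$ be an integral curve
over $F$, finite of degree $\delta$ over $\PP^1_F$.
Suppose that there is a nonconstant $F$-morphism $\Gamma\to S_F$ whose image
contains a point lying over the generic point of $S$.
Then $\delta\ge\cg(S)$.
\item[(ii)] We have $\sigma(S)\ge\cg(S)$.
\end{itemize}
\end{lemm}

\begin{proof}
For (i), an irreducible component of $\Gamma_{\bar F}$ surjects onto $\Gamma$.
So its image in $S_{\bar F}$ is a curve, containing a point over the generic
point of $S$.
The normalization of this image has gonality at most $\delta$, since it is
dominated by a curve of gonality at most $\delta$.
Spreading it out over a finitely generated $k$-subalgebra of $\bar F$ gives a
covering family.

For (ii), take $Z$, $p$, $q$ as in \eqref{eqn.corr}, with $S$ in place of $X$.
Let $F=k(Z)$, and let $z\in Z(F)$ be the generic point.
At $z$ the map $q$ is \'etale, and the map $Z\dashrightarrow S$ has nonzero
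differential.
Choose a tangent vector at $z$ outside the kernel of this differential, and take
the line in $\PP^{\dim Z}_F$ through $q(z)$ in the corresponding direction.
Now apply (i) to the smooth projective model of the component through $z$ of the
preimage of this line.
\end{proof}

The next lemma is an instance of the Cayley--Bacharach argument of \cite{BCD}
and \cite{BDELU}.

\begin{lemm}
\label{lem.quadrics}
Let $S\subset\PP^{m+r}_k$ be a smooth complete intersection of $r$ quadrics,
with $r>m\ge 1$.
Then $\cg(S)\ge 2(r-m)$.
\end{lemm}

\begin{proof}
We have $\omega_S=\cO_S(\rho)$ with $\rho=r-m-1\ge 0$.
In particular $S$ is not uniruled, and the union $\Sigma$ of the lines contained
in $S$ is a proper closed subset.

Take a covering family $\varphi\colon\cC\to S$ with base $B$, whose general
fiber $C$ has gonality $\delta$.
After replacing $B$ by a suitable subvariety, we may suppose that $B$ is smooth
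and $\varphi$ is generically finite.
The ramification formula and adjunction give
$$\omega_C\cong\varphi^*\cO_S(\rho)|_C\otimes\cO_C(D),$$
with $D$ effective.
Let $y_1+\dots+y_\delta$ be a general fiber of a map $C\to\PP^1$ of degree
$\delta$; it is the divisor of zeros of a rational function $\psi$.
The points $y_i$ lie outside $D$, and their images in $S$ are distinct and lie
outside $\Sigma$.
No three of these images are collinear, since a line meeting $S$ in three points
is contained in $S$.

Suppose that $\delta\le 2\rho+1$.
Divide $y_2,\ldots,y_\delta$ into $\rho$ groups, each of at most two points.
The image of each group lies in a hyperplane which avoids $\varphi(y_1)$.
The product of these hyperplanes gives a regular $1$-form $\omega$ on $C$,
vanishing at $y_2,\ldots,y_\delta$ but not at $y_1$.
Then $\omega/\psi$ has exactly one pole, and that pole is simple.
This contradicts the residue theorem, so $\delta\ge 2\rho+2$.
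\end{proof}

\section{Specialization}
\label{sec.specialization}

We first recall that $R$-equivalence specializes, with no smoothness assumption
\cite{kollar04}, \cite{madore}.

\begin{lemm}
\label{lem.chain}
Let $F$ be a field, $R=F[[\tau]]$, and $H$ a projective $R$-scheme with special
fiber $H_0$.
Let $\theta\colon\PP^1_{F((\tau))}\to H$ be an $R$-morphism.
Then there are points $h_0,\ldots,h_\nu\in H_0(F)$, with $h_0$ and $h_\nu$ the
reductions of $\theta(0)$ and $\theta(1)$, such that for each $i\ge1$ both
$h_{i-1}$ and $h_i$ are images of $F$-points under an $F$-morphism
$\PP^1_F\to H_0$.
\end{lemm}

\begin{proof}
The rational map $\PP^1_R\dashrightarrow H$ becomes a morphism after finitely
many blow-ups of closed points.
So it suffices to find such a chain, joining the reductions of the sections $0$
and $1$, on every regular surface obtained in this way.
On $\PP^1_R$ we take the special fiber.
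Suppose that we have a chain, and blow up a closed point $y$.
The morphisms from $\PP^1_F$ and the two sections lift to the blow-up.
Lifts which met at a point other than $y$ still meet there.
If $y$ is one of the points $h_i$, then $y$ is $F$-rational and the exceptional
curve is $\PP^1_F$.
The lifts pass through $F$-points of this curve, and we insert it into the
chain.
\end{proof}

For a field $F$ of characteristic $0$, let
$F\pu{t}=\bigcup_{i\ge1}F((t^{1/i}))$ be the field of Puiseux series.
Its finite extensions are the fields $F'\pu{t}$, with $F'/F$ finite of the same
degree.
In particular, it is algebraically closed when $F$ is.

\begin{prop}
\label{prop.criterion}
Let $k$ be an algebraically closed field of characteristic $0$, and
$K=k\pu{t}$.
Let $\cX$ be a projective $k[[t]]$-scheme, with special fiber $\cX_0$, such that
$X=\cX_K$ is a variety.
Suppose given a $k$-morphism $\pi\colon\cX_0\to\PP^N_k$, a closed subvariety
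$S\subset\PP^N_k$ of positive dimension, and an open subset $T\subset\cX_0$ with
$\pi(T)\subset S$.
Let $F$ be an extension of $k$, let $s\in S(F)$ lie over the generic point of
$S$, and let $E$ be a positive integer.
Assume the following.
\begin{itemize}
\item[(i)] We have $\cg(S)\ge E$.
\item[(ii)] For every extension $L/F$ of degree less than $E$, each point
$y\in\cX_0(L)$ with $\pi(y)=s$ belongs to $T(L)$.
\item[(iii)] The points $P\in X(F\pu{t})$ whose reduction $\bar P\in\cX_0(F)$
satisfies $\pi(\bar P)=s$ are Zariski dense in $X$.
\end{itemize}
Then $\sigma(X)\ge E$.
\end{prop}

\begin{proof}
Let $n=\dim X$.
Suppose that we have $Z$, $p$, $q$ over $K$ as in \eqref{eqn.corr}, with
$\deg(p)=a$, $\deg(q)=\delta$, and $a\delta<E$.
After shrinking $Z$, we may suppose that $p$ is a morphism, and that $q$ is a
finite flat morphism onto an affine open subset $V\subset\A^{n+l}_K$.
Choose an immersion $Z\to\PP^M_K$.
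Together with $q$ and the first component of $p$, it gives a closed immersion
$$Z\to V\times X\times\PP^M.$$
Thus we have a morphism $V\to H$, where $H$ is the Hilbert scheme of subschemes
of length $\delta$ in the fibers of $\cX\times\PP^M$ over $k[[t]]$.
The scheme $H$ is projective over $k[[t]]$.

There is a dense open subset $U\subset X\times\PP^l$ over which $p$ is finite
and flat of degree $a$.
By (iii), there is an $F\pu{t}$-point $(P,Q)$ of $U$ with $\pi(\bar P)=s$.
It lifts to a point
$$z\in Z(F'\pu{t}),\qquad [F':F]\le a.$$
Let us say that a subscheme of $(\cX_0\times\PP^M)_{F'}$ \emph{meets $s$} if its
image in $\PP^N_{F'}$, under the map induced by $\pi$, contains the rational
point $s$.

Choose $v\in V(K)$.
The reduction in $H$ of the subscheme $q^{-1}(q(z))$ contains the reduction of
$z$, so it meets $s$.
The reduction of $q^{-1}(v)$ is defined over $k$.
Its image in $\PP^N$ consists of $k$-points, so it does not meet $s$, since
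$\dim S>0$.

The line from $q(z)$ to $v$, parametrized so that these points correspond to $0$
and $1$, gives a morphism from $\PP^1$ to $H$.
It is defined over $F'((t^{1/i}))$ for some $i$.
By Lemma \ref{lem.chain}, there is then a closed subscheme
$$\cZ\subset\PP^1_{F'}\times_{F'}(\cX_0\times\PP^M)_{F'},$$
finite and flat of degree $\delta$ over $\PP^1_{F'}$, whose fiber over one
$F'$-point meets $s$, while its fiber over another does not.

Let $\gamma$ be a point of the first fiber which maps to $s$, and let $\Gamma$
be an irreducible component of $\cZ$ through $\gamma$, with its reduced
structure.
By flatness, $\Gamma$ surjects onto $\PP^1_{F'}$, with degree at most $\delta$.
The residue field of $\gamma$ has degree at most $\delta$ over $F'$, hence at
most $a\delta<E$ over $F$.
By (ii), $\gamma$ maps into $T$.
As $T$ is open, a dense open subset of $\Gamma$ maps into $T$, and therefore the
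morphism $\Gamma\to\PP^N_{F'}$ factors through $S_{F'}$.
Its image contains $s$.
Since $\delta<E$, it is constant, by (i) and Lemma \ref{lem.generic}(i).
So every fiber of $\cZ$ over an $F'$-point meets $s$, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}
\label{sec.proof}

The degenerations will be built from the following data.
Let $m$, $r$, $b$, $c$ and $e_1,\ldots,e_c$ be positive integers with $r\ge c$,
and put $N=m+r$.
A \emph{monomial system} of type $(m,r,b;e_1,\ldots,e_c)$ consists of a set
$\cA$ of $N$ nonconstant monomials in $z_1,\ldots,z_m$, and of monomials
$\mu_{ji}$, for $1\le j\le c$ and $1\le i\le r$, subject to four conditions.
\begin{itemize}
\item[(M1)] The set $\cA$ contains $z_1,\ldots,z_m$, as well as every
nonconstant divisor of each of its elements.
\item[(M2)] Each $\mu_{ji}$ is a product of at most $b$ elements of $\cA$
(possibly the empty product).
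\item[(M3)] For $j\ne j'$, no variable occurs in both $\mu_{ji}$ and
$\mu_{j'i'}$.
\item[(M4)] For $i\ne i'$, some variable occurs in $\mu_{ji}/\mu_{ji'}$ with an
exponent that is nonzero and prime to $e_j$.
\end{itemize}

Now let $X$ be as in Theorem \ref{thm.main}, and put $N=n+1$ and
$e=\lfloor(d-1)/2\rfloor$.
We may suppose that $e\ge 2$.
There are five steps; the last two use propositions proved in
Sections \ref{sec.forms} and \ref{sec.degeneration}.

\medskip

\emph{Step 1.} Small dimension.
If $d-n\ge 2$, then $\sigma(X)\ge d-n$, by \eqref{eqn.bdelu} and
Lemma \ref{lem.generic}(ii).
Since $d\ge 2e+1$, this proves the theorem for $n\le e+1$.
It also gives the assertions for $(n,d)=(6,9)$ and $(6,10)$.
So from now on we assume that
$$N\ge e+3\qquad\text{and}\qquad (N,e)\ne(7,4).$$

\medskip

\emph{Step 2.} Choice of a monomial system.
Let $\ell=2$ if $e$ is even, and $\ell=3$ if $e$ is odd.
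Let $m$ be the least positive integer with $N\le\ell^m+m$, and put $r=N-m$.
As $N\ge5$, we have $m\ge 2$ and $\ell^{m-1}\le r\le\ell^m$.
List the monomials in $z_1,\ldots,z_m$ with all exponents less than $\ell$, in
order of increasing degree, and continue the list with
$z_1^{\ell},z_1^{\ell+1},\ldots$.
Let $\cA$ consist of the first $N$ nonconstant terms, and let
$\mu_{11},\ldots,\mu_{1r}$ be the first $r$ terms.
The nonzero exponents in a quotient $\mu_{1i}/\mu_{1i'}$ have absolute value
less than $\ell$, so they are prime to $e$.
We have obtained a monomial system of type $(m,r,1;e)$.

\medskip

\emph{Step 3.} We check that
\begin{equation}
\label{eqn.numerics}
2(r-m)=2N-4m\ge e.
\end{equation}
Since $e\le N-3$, it is enough to have $N\ge 4m-3$.
This is clear for $m=2$.
It follows from $N\ge\ell^{m-1}+m$ when $\ell=3$ and $m\ge3$, and when $\ell=2$
and $m\ge 5$.
For $\ell=2$ and $m=3$ or $4$, it fails only for $N=7$, $8$, $12$, where
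$2N-4m$ equals $2$, $4$, $8$, respectively.
In these cases $e$ is even, $e\le N-3$, and $(N,e)\ne(7,4)$, so
\eqref{eqn.numerics} still holds.
In particular, $r>m$.

\medskip

\emph{Step 4.} (Proposition \ref{prop.forms})
From the monomial system we obtain a smooth complete intersection
$S\subset\PP^N$ of $r$ quadrics, and a diagonal form of degree $e$ in $r$
variables.
Its coefficients are polynomials of degree at most $1$, and at the generic point
of $S$ it has no nontrivial zero in an extension of degree less than $e$.

\medskip

\emph{Step 5.} (Proposition \ref{prop.degeneration})
We substitute the equations of $S$ into this form, and perturb the resulting
polynomial to a very general one of degree $d\ge 2e+1$.
Proposition \ref{prop.criterion} applies to this degeneration and yields
$$\sigma(X)\ge\min\{e,\,2(r-m)\}.$$
By \eqref{eqn.numerics}, the right-hand side is $e$.
The upper bound in the theorem follows from \eqref{eqn.upper}.
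\qed

\section{Diagonal forms over intersections of quadrics}
\label{sec.forms}

In this section we construct $S$ as a small deformation of a variety
parametrized by monomials.
We identify $\A^N$ with the open subset $x_0\ne 0$ of $\PP^N$.

\begin{prop}
\label{prop.forms}
Suppose given a monomial system of type $(m,r,b;e_1,\ldots,e_c)$.
Put $N=m+r$ and $k=\C\pu{\varepsilon}$.
Then there exist
\begin{itemize}
\item polynomials $g_1,\ldots,g_r$ on $\A^N_k$ of degree at most $2$, whose
homogenizations in degree $2$ define a smooth complete intersection
$S\subset\PP^N_k$,
\item polynomials $u_{ji}$ on $\A^N_k$ of degree at most $b$, for
$1\le j\le c$ and $1\le i\le r$,
\item an extension $F$ of $k$, and a point $s\in(S\cap\A^N)(F)$ lying over the
generic point of $S$,
\end{itemize}
with the following properties.
\begin{itemize}
\item[(i)] The matrix $(u_{ji}(s))$ has rank $c$.
\item[(ii)] If $L/F$ is a finite extension and the system
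\begin{equation}
\label{eqn.system}
\sum_{i=1}^r u_{ji}(s)\,w_i^{e_j}=0,\qquad j=1,\ldots,c,
\end{equation}
has a nonzero solution in $L^r$, then $[L:F]\ge e_1\cdots e_c$.
\end{itemize}
\end{prop}

\begin{proof}
Label the coordinates of $\A^N$ as $x_\mu$, for $\mu\in\cA$.
Each of the $r$ elements $\mu\in\cA$ of degree at least $2$ can be written as
$\mu'\mu''$ with $\mu',\mu''\in\cA$, by (M1).
Fix such factorizations, and let $g_1^0,\ldots,g_r^0$ be the polynomials
$$x_\mu-x_{\mu'}x_{\mu''}.$$
Choose complex quadratic polynomials $g^1_1,\ldots,g^1_r$ which define a smooth
complete intersection in $\PP^N$, and put
$$g_i=g_i^0+\varepsilon g_i^1.$$
Defining a smooth complete intersection is an open condition on $r$-tuples of
quadrics, and $\varepsilon$ is transcendental over $\C$.
So the $g_i$ define a smooth complete intersection $S$ over $k$.
It has dimension $m\ge 1$, and hence is irreducible.

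Let $F=\C(z_1,\ldots,z_m)\pu{\varepsilon}$.
The $g_i^0$ vanish at the point $x_\mu=\mu$.
Their Jacobian matrix with respect to the variables $x_\mu$ with
$\deg\mu\ge 2$, ordered by degree, is unitriangular.
By Hensel's lemma there is a point $s\in(S\cap\A^N)(F)$ with
\begin{equation}
\label{eqn.point}
x_{z_i}(s)=z_i,\qquad
x_\mu(s)\in\mu+\varepsilon\,\C(z_1,\ldots,z_m)[[\varepsilon]].
\end{equation}
The $z_i$ are algebraically independent over $k$, since the term of lowest order
in $\varepsilon$ of a relation would be a relation over $\C$.
So $s$ lies over the generic point of $S$.

Write $\mu_{ji}$ as a product of at most $b$ elements of $\cA$, and let $u_{ji}$
be the product of the corresponding coordinates.
By \eqref{eqn.point}, $u_{ji}(s)$ reduces to $\mu_{ji}$ modulo $\varepsilon$.
By (M3) and (M4), the $c!$ terms in the expansion of
$\det(\mu_{ji})_{1\le j,i\le c}$ are, up to sign, distinct monomials.
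This proves (i).

Let $v$ be the composite of the $\varepsilon$-adic valuation of $F$ with the
lexicographic monomial valuation of its residue field $\C(z_1,\ldots,z_m)$.
The value group is $\Lambda=\Q\times\Z^m$, and
$v(u_{ji}(s))=(0,\alpha_{ji})$, where $\alpha_{ji}$ is the exponent vector of
$\mu_{ji}$.
Given $L$ as in (ii), extend $v$ to $L$.
The new value group $\Lambda_L$ is contained in $\Q\times\Q^m$, and
$$[\Lambda_L:\Lambda]\le[L:F].$$
Each equation in \eqref{eqn.system} has a nonzero term, so it has two nonzero
terms of equal valuation.
Hence for every $j$ there are indices $i\ne i'$, depending on $j$, such that
$$\lambda_j:=\Big(0,\frac{\alpha_{ji'}-\alpha_{ji}}{e_j}\Big)
=v(w_i/w_{i'})\in\Lambda_L.$$
By (M4), the class of $\lambda_j$ in $\Lambda_L/\Lambda\subset(\Q/\Z)^m$ has
order $e_j$.
By (M3), the $\lambda_j$ are supported on pairwise disjoint sets of coordinates.
So their classes generate a subgroup of order $e_1\cdots e_c$, which
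proves (ii).
\end{proof}

\section{Degenerations of high multiplicity}
\label{sec.degeneration}

We now produce a model to which Proposition \ref{prop.criterion} applies.
Its geometric generic fiber is birational to a very general complete
intersection, so no semicontinuity property of $\sigma$ is needed.

\begin{prop}
\label{prop.degeneration}
Suppose that there is a monomial system of type $(m,r,b;e_1,\ldots,e_c)$, with
$r>m$.
Let $N=m+r$, and let $X\subset\PP^N$ be a very general complex complete
intersection of hypersurfaces of degrees $d_1,\ldots,d_c$, where
$d_j\ge 2e_j+b$ for all $j$.
Then
$$\sigma(X)\ge\min\{e_1\cdots e_c,\ 2(r-m)\}.$$
\end{prop}

\begin{proof}
Let $E$ be the minimum in the statement, and let $n=N-c$; note that
$n\ge m\ge1$.
We use the notation of Proposition \ref{prop.forms}, and put $K=k\pu{t}$.
Let $k_0\subset k$ be the field generated by the coefficients of the $g_i$ and
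the $u_{ji}$.
Choose polynomials $h_j$ of degree $d_j$ on $\A^N_k$, such that the coefficients
of all the monomials of degree at most $d_j$, for all $j$, are algebraically
independent over $k_0$.
Define
\begin{equation}
\label{eqn.family}
f_j=\sum_{i=1}^r u_{ji}\,\big(g_i^{e_j}-t^{e_j}\big)+t^{e_j+1}h_j,
\qquad j=1,\ldots,c.
\end{equation}
The polynomial $f_j$ has degree $d_j$, and the coefficients of
$f_1,\ldots,f_c$ are algebraically independent over $k_0(t)$, hence over $\Q$.
Both $\C$ and $K$ are algebraically closed of characteristic $0$ and have the
cardinality of the continuum.
So there is a field isomorphism $\C\to K$ which carries the equations of $X$ to
the homogenizations of the $f_j$.
This does not change $\sigma$, and from now on $X$ denotes the smooth complete
intersection over $K$ defined by \eqref{eqn.family}.

Let $X^\circ\subset\A^N_{k((t))}$ be the common zero locus of the $f_j$.
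Embed it into $\PP^N\times\PP^r$ by
$$x\mapsto\big(x,\,(t:g_1(x):\cdots:g_r(x))\big),$$
and let $\cX$ be its closure in $(\PP^N\times\PP^r)_{k[[t]]}$.
Then $\cX_K$ is a variety, birational to $X$.
Write $(w_0:\cdots:w_r)$ for the coordinates on $\PP^r$.
The relations
\begin{gather}
g_iw_0=tw_i,\qquad i=1,\ldots,r,
\label{eqn.rel1}\\
\sum_{i=1}^r u_{ji}\,\big(w_i^{e_j}-w_0^{e_j}\big)+t\,h_jw_0^{e_j}=0,
\qquad j=1,\ldots,c,
\label{eqn.rel2}
\end{gather}
hold on $X^\circ$, and therefore on $\cX\cap(\A^N\times\PP^r)$.
Let $\pi\colon\cX_0\to\PP^N_k$ be the projection, and let $T\subset\cX_0$ be the
open subset where $x_0\ne 0$ and $w_0\ne 0$.
By \eqref{eqn.rel1}, we have $\pi(T)\subset S$.
It remains to verify the three hypotheses of Proposition \ref{prop.criterion}.

Hypothesis (i) is Lemma \ref{lem.quadrics}.

For (ii), let $y$ be an $L$-point of $\cX_0$ outside $T$, with $\pi(y)=s$.
Since $s$ lies in $\A^N$, we have $w_0=0$ at $y$.
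By \eqref{eqn.rel2}, the remaining coordinates $w_i$ form a nonzero solution of
\eqref{eqn.system}.
So $[L:F]\ge E$, by Proposition \ref{prop.forms}(ii).

For (iii), let $\cY\subset(\A^N\times\A^r)_{F[[t]]}$ be defined by
\eqref{eqn.rel1} and \eqref{eqn.rel2}, with $w_0=1$.
Its generic fiber is $X^\circ_{F((t))}$, and its special fiber contains the
$F$-point $y_0=(s,(1,\ldots,1))$.
At $y_0$ the Jacobian matrix of the equations, with respect to $x$ and $w$, is
$$\begin{pmatrix}
\big(\frac{\partial g_i}{\partial x_\mu}(s)\big) & 0\\[3pt]
0 & \big(e_ju_{ji}(s)\big)
\end{pmatrix}.$$
It has rank $r+c$, by the smoothness of $S$ and
Proposition \ref{prop.forms}(i).
So a neighborhood of $y_0$ in $\cY$ has an \'etale morphism to
$\A^n_{F[[t]]}$ sending $y_0$ to the origin.
By Hensel's lemma, this morphism identifies the $F[[t]]$-points of $\cY$
reducing to $y_0$ with $(tF[[t]])^n$, which is Zariski dense in affine space.
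The closure of this set of points in the generic fiber thus has dimension $n$.
As $X^\circ$ is geometrically irreducible of dimension $n$, the set is dense.
Each of its points reduces to $s$ in $\PP^N$, which gives (iii).

We conclude that $\sigma(X)=\sigma(\cX_K)\ge E$.
\end{proof}

The factor $2$ in the condition on the degree cannot be dropped from this
construction.
A hypersurface of degree $d$ with multiplicity greater than $d/2$ along $S$
contains the secant lines of $S$.
When $S$ is not linear, the line from $s$ to a general $k$-point of $S$ then
gives a rational point of the projectivized normal cone at $s$.

\section{Complete intersections}
\label{sec.ci}

For several equations we need $c$ separate supplies of monomials.
There is room for them once the coefficients $u_{ji}$ are allowed to be
quadratic.

\begin{proof}[Proof of Theorem \ref{thm.ci}]
Put $e_j=\lfloor d_j/2\rfloor-1$, so that $e_j\ge 1$ and $d_j\ge 2e_j+2$.
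Let $\nu$ be the least integer with $4^\nu\ge N$, and put
$$m=2c\nu,\qquad r=N-m.$$
We have $N\ge 16c^2\ge 64$, so $\nu\ge 3$, and $2^\nu<2\sqrt N$.
Also $\nu\le\sqrt N/2$: this is clear for $\nu=3$, and for $\nu\ge4$ we have
$\nu\le 2^{\nu-2}<\sqrt N/2$.
As $c\le\sqrt N/4$, it follows that $m\le N/4$.
Hence $r\ge c$, $r>m$, and
\begin{equation}
\label{eqn.ci}
2(r-m)=2N-4m\ge N\ge E.
\end{equation}

Divide the variables $z_1,\ldots,z_m$ into $2c$ blocks of size $\nu$.
The number of nonconstant squarefree monomials which involve only one block is
$$2c(2^\nu-1)<4c\sqrt N\le N.$$
Let $\cA$ consist of these, together with as many of $z_1^2,z_1^3,\ldots$ as are
needed to reach $N$ elements.
For each $j$, there are $4^\nu\ge r$ squarefree monomials in the variables of
the blocks $2j-1$ and $2j$; choose $r$ distinct ones as
$\mu_{j1},\ldots,\mu_{jr}$.
Each is a product of at most two elements of $\cA$, and the nonzero exponents in
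a quotient of two of them are $\pm1$.
So we have a monomial system of type $(m,r,2;e_1,\ldots,e_c)$.
Proposition \ref{prop.degeneration} and \eqref{eqn.ci} give $\sigma(X)\ge E$.
\end{proof}

\end{document}
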